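\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[letterpaper,hmargin=1.3in,vmargin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}

\title{Plane embeddings with almost polynomially many slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that every planar graph of maximum degree $\Delta$ has a crossing-free straight-line embedding with $\Delta^{O(\log\log\Delta)}$ edge slopes. The best previous bound was $2^{O(\Delta)}$. We start from a pattern of overlapping disks and move the vertices, one at a time, to positions with short binary descriptions. Every move distorts its surroundings, and the difficulty is to keep these distortions from adding up. We use moves that are harmonic except on the rim of their support and in a disk without vertices. The earlier moves affect the choice of the next one through a single complex number, and we choose the move so that the distortion on its rim counteracts theirs.
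\end{abstract}

\section{Introduction}

\paragraph{Problem Setting.}
The \emph{planar slope number} of a planar graph is the smallest number of edge slopes in a straight-line embedding without crossings. A vertex of degree $\Delta$ forces $\lceil\Delta/2\rceil$ slopes. We ask how many slopes suffice for all planar graphs of maximum degree $\Delta$, regardless of their number of vertices.

\paragraph{Related Work.}
Dujmovi\'c, Eppstein, Suderman and Wood~\cite{desw} asked whether the planar slope number is bounded by a function of $\Delta$. Keszegh, Pach and P\'alv\"olgyi~\cite{kpp} proved this in 2010, with the bound $2^{O(\Delta)}$. They represent the graph by touching disks, as Malitz and Papakostas~\cite{mp} did for the angular resolution. Then they round every center to a dyadic grid whose mesh is proportional to the radius of its disk. Adjacent radii can differ by a factor exponential in $\Delta$, and this factor enters the number of slopes. To our knowledge it has remained open whether exponentially many slopes are ever needed.

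Better bounds are known for special classes. Planar partial 3-trees can be drawn with $O(\Delta^5)$ slopes~\cite{jel}, and outerplanar graphs with $\Delta-1$ slopes if $\Delta\ge4$~\cite{kmw}. For recent work on slopes under area constraints see~\cite{bkkp}.

\paragraph{Lower Bounds.}
The known lower bounds are linear in $\Delta$, see~\cite{kpp}.

\paragraph{Crossings and Bends.}
Planarity is essential. Graphs of maximum degree $5$ can need arbitrarily many slopes even if crossings are allowed~\cite{bmw,pp}. Straight edges are the source of the difficulty: with one bend per edge, $2\Delta$ slopes suffice for planar graphs~\cite{kpp}.

\paragraph{Results.}
We prove that the planar slope number is at most $\Delta^{O(\log\log\Delta)}$ (Theorem~\ref{thm:main}). The slopes come from a set that depends only on $\Delta$. For a graph with $n$ vertices, the coordinates are integers with $O(n\log\Delta)$ bits. This rules out exponential growth. It falls short of a polynomial bound, which remains open.

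Our strategy resembles that of the grid embedding of 3-polytopes by Rib\'o Mor, Rote and Schulz~\cite{rrs}. In Tutte's barycentric embedding the interior vertices are in equilibrium, but forces remain on the boundary. Their Substitution Lemma shows that the interior, however large, enters these forces through only a few numbers. The forces can then be canceled by solving a system of constant size, and the solution is scaled to a grid.

We work with displacements of the plane. The analogue of the barycentric condition is the requirement that the displacement be holomorphic. Such a displacement preserves the shape of small faces, but it cannot have bounded support, so a residue remains where we cut it off. Our Substitution Lemma replaces all earlier displacements by one number. A linear system in three unknowns then turns the residue against the distortion that is already present, and also puts one vertex on a grid point. The use of disks and dyadic grids is taken from~\cite{kpp}.

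\section{Disk Patterns}
\label{sec:disks}

We identify the plane with $\C$ and write $\Z^2$ for the integer grid. Logarithms are binary, and all constants in $O(\cdot)$ are absolute.

We may assume that our graph $G$ is a simple plane triangulation. Indeed, first connect its components. Then put a cycle into every face, with one new vertex for every corner and one for every edge of the boundary walk. Join the new vertex to that corner or to both ends of that edge, and triangulate the inside of the cycle by a zigzag. The number of vertices and the maximum degree grow by a constant factor. From now on $G$ has $n$ vertices, $\Delta\ge16$ bounds its degrees, and $\Lambda:=\log\Delta$.

The following is the circle pattern theorem for the constant overlap angle $\arccos 0.9<\pi/3$, in the Euclidean form in which it is proved by Marden and Rodin~\cite{mr}.

\begin{thm}[Koebe, Andreev, Thurston]
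There are radii $r_v>0$, equal to $1$ at the three outer vertices, and a plane straight-line embedding $v\mapsto p_v$ of $G$, such that every edge $uv$ satisfies
\begin{equation}\label{eq:pattern}
|p_u-p_v|^2=r_u^2+r_v^2+1.8\,r_ur_v .
\end{equation}
\end{thm}

Let $D_v$ be the closed disk of radius $r_v$ around $p_v$. By~\eqref{eq:pattern}, the length of an edge $uv$ lies between $\max(r_u,r_v)$ and $r_u+r_v$. We let the disks overlap because touching disks would give almost flat triangles.

\begin{lem}\label{lem:geometry}
\begin{enumerate}
\item Every angle of an interior face is smaller than $155^\circ$.
\item For all $u\ne v$ we have $|p_u-p_v|^2\ge r_u^2+r_v^2+1.8\,r_ur_v$. In particular, $p_v\notin D_u$.
\item No point has distance at most $\rho/10$ from three disks of radius at least $\rho$.
\end{enumerate}
\end{lem}
\begin{proof}
1. For a face $uvw$, equation~\eqref{eq:pattern} gives
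\[\langle p_v-p_u,p_w-p_u\rangle=r_u^2+0.9\,r_u(r_v+r_w)-0.9\,r_vr_w>-0.9\,|p_v-p_u|\,|p_w-p_u|.\]

2. Let $z=(1-t)p_v+tp_w$ lie on the side opposite to $u$. With $x=(1-t)r_v$ and $y=tr_w$ we get
\[|z-p_u|^2=r_u^2+1.8\,r_u(x+y)+x^2+y^2-1.8\,xy>r_u^2 .\]
Hence the part of $D_u$ in the outer triangle lies in the open star of $u$. Non-adjacent vertices $u,v$ have disjoint open stars, so $|p_u-p_v|>r_u+r_v$ for them.

3. Let $z$ be such a point, and let $D_u,D_v$ be two of the disks. By part~2,
\[2\langle p_u-z,p_v-z\rangle\le0.2\,\rho(r_u+r_v)+0.02\,\rho^2-1.8\,r_ur_v\le-1.38\,r_ur_v ,\]
whereas $|p_u-z|\,|p_v-z|\le1.21\,r_ur_v$. So the three centers are seen from $z$ at pairwise angles above $120^\circ$, which is impossible.
\end{proof}

Next we need an explicit version of the ring lemma of Rodin and Sullivan~\cite{rs}.

\begin{lem}\label{lem:ring}
If $u$ is a neighbor of $v$, then $r_u\ge(20\Delta)^{-\deg v}\,r_v$.
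\end{lem}
\begin{proof}
Otherwise the pigeonhole principle gives $\rho\le r_v$ such that $r_u<\rho/(20\Delta)$ and no neighbor of $v$ has its radius in $[\rho/(20\Delta),\rho)$. Call the neighbors \emph{small} or \emph{large} accordingly.

Suppose that there are at least two large neighbors. Walk from $u$ along the cycle of neighbors, in both directions, up to the first large one. The two disks found in this way and $D_v$ all have distance at most $\rho/10$ from $p_u$. This contradicts Lemma~\ref{lem:geometry}.

So there is at most one large neighbor, and $v$ is an interior vertex. All edges of the cycle except at most two join small neighbors. These edges have total length at most $\rho/10$ and lie outside $D_v$, so they subtend less than $6^\circ$ at $p_v$. The angle sum at $v$ is then below $2\cdot155^\circ+6^\circ$, a contradiction.
\end{proof}

\begin{defn}[Hub, Class]
For every vertex $u$ fix a vertex of largest radius among $u$ and its neighbors. We call it the \emph{hub} of $u$ and denote its radius by $L_u$. The vertices with the same hub form a \emph{class}.
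\end{defn}

A class has at most $\Delta+1$ vertices. Every side of a face at $u$ has length at most $2L_u$. By Lemma~\ref{lem:ring},
\begin{equation}\label{eq:range}
0\le\log(L_u/r_u)\le\Delta^2 .
\end{equation}
At every scale below $L_u$ there is empty space next to $u$:

\begin{lem}\label{lem:empty}
For $0<\rho\le L_u/2$ there is a point $a$ with $\rho/4\le|a-p_u|\le\rho$, such that the closed disk of radius $|a-p_u|/2$ around $a$ contains no point $p_v$.
\end{lem}
\begin{proof}
If $\rho\le2r_u$, take any $a$ at distance $\rho/4$ from $p_u$. The disk then lies in $D_u\setminus\{p_u\}$. Otherwise the hub $h$ of $u$ is different from $u$, and we take $a$ on the edge $uh$ at distance $\rho$ from $p_u$. Then $\rho\le|a-p_h|\le r_h-\rho/2$, so the disk lies in $D_h\setminus\{p_h\}$.
\end{proof}

\section{The Embedding Algorithm}

We construct a diffeomorphism $F$ of the plane, put every vertex $u$ at $q_u:=F(p_u)$, and draw the edges straight. Sections~\ref{sec:move} and~\ref{sec:compose} describe the building blocks of $F$. In Section~\ref{sec:grid} we choose them, and in Section~\ref{sec:analysis} we count the slopes.

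We set $\eps:=\eps_0/\Lambda$ for a sufficiently small absolute constant $\eps_0>0$. The constants in error terms that involve $\eps$ do not depend on $\eps_0$.

\subsection{Moving a Single Vertex}
\label{sec:move}

For a smooth orientation-preserving diffeomorphism $\Phi$ of the plane let
\[\mu_\Phi:=\bar\partial\Phi/\partial\Phi,\qquad N_\Phi:=\|(D\Phi)^{-1}D^2\Phi\|.\]
The Beltrami coefficient $\mu_\Phi$ measures how far $D\Phi$ is from a similarity, and $N_\Phi$ measures how fast $D\Phi$ changes. If $N_\Phi=O(\eps/\rho)$ on a disk of radius $O(\rho)$, then Gronwall's inequality gives
\begin{equation}\label{eq:gronwall}
D\Phi(z')=D\Phi(z)\,(I+O(\eps))\quad\text{for all $z,z'$ in this disk.}
\end{equation}
The chain rule gives the composition formula (see~\cite{ahl})
\begin{equation}\label{eq:beltrami}
|\mu_{\Phi\circ M}(z)|=\frac{|\mu+\nu|}{|1+\mu\bar\nu|}\le|\mu|+|\nu|,
\qquad \mu=\mu_\Phi(M(z)),\quad \nu=\bar\partial M(z)\big/\,\overline{\partial M(z)}.
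\end{equation}

Fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ that vanishes outside $[1/8,200]$, equals $1$ on $[1/4,100]$, and is non-increasing on $[100,200]$.

\begin{defn}[Move]
Let $u$ be a vertex and let $a$ be a point as in Lemma~\ref{lem:empty}. Use the coordinate $\zeta=(z-a)/(p_u-a)$. A \emph{move} of $u$ with \emph{pole} $a$ is a map
\[M(\zeta)=\zeta+\eps\,\chi(|\zeta|)\,g(\zeta),\qquad
g(\zeta)=\frac c\zeta+\frac{3s+t-2c}{\zeta^2}+\frac{c-2s-t}{\zeta^3},\]
where $c,s\in\C$, $|c|=1$, $|s|\le1$, and $t\in[-1,1]$. Its \emph{size} is $\sigma=|p_u-a|$, its \emph{support} is the disk $|\zeta|\le200$, and its \emph{hole} is the disk $|\zeta|\le1/4$.
\end{defn}

The coefficients of $g$ solve the three linear conditions that $g$ has residue $c$, that $g(1)=s$, and that $g'(1)=t$. In the original coordinate we therefore have, for every $c$,
\begin{equation}\label{eq:jet}
M(p_u)=p_u+\eps s\,(p_u-a),\qquad DM(p_u)=(1+\eps t)\,I .
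\end{equation}
Moreover, $DM=I+O(\eps)$ everywhere. Thus $M$ is a diffeomorphism that maps its support onto itself and displaces points by $O(\eps\sigma)$. We fix an absolute constant $C$ with $N_M\le C\eps/\sigma$.

The next lemma chooses $c$ and leaves $s$ and $t$ free.

\begin{lem}[Substitution Lemma]\label{lem:substitution}
There is an absolute constant $A$ with the following property. Let $u$ and $a$ be given, and suppose that $N_\Phi\le C\eps/\sigma$ on the support. Then there is a value of $c$, which depends on $\Phi$ only through $\mu_\Phi(a)$, such that for all $s$ and $t$
\[|\mu_{\Phi\circ M}(z)|\le
\begin{cases}
\max\bigl(|\mu_\Phi(M(z))|,\,A\eps\bigr)&\text{for $z$ outside the hole},\\
|\mu_\Phi(M(z))|+A\eps&\text{for $z$ in the hole}.
\end{cases}\]
\end{lem}
\begin{proof}
We work in the coordinate $\zeta$, which does not change the modulus of Beltrami coefficients. Let $\mu_0$ be the coefficient of $\Phi$ at the pole, and choose $c$ with $\mu_0=|\mu_0|\,c$. In~\eqref{eq:beltrami} we have $\nu=O(\eps)$, so we may assume $|\nu|\le A\eps/4$. This settles the hole, and all points with $|\mu|\le A\eps/2$. For $1/4\le|\zeta|\le100$ and outside the support, $M$ is holomorphic and $\nu=0$.

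It remains to treat a point of the rim $100\le|\zeta|\le200$ with $|\mu|>A\eps/2$. There
\[\bar\partial M=\frac{\eps\,\chi'(|\zeta|)}{2|\zeta|}\,\zeta g(\zeta),\qquad \chi'\le0,\qquad|\zeta g(\zeta)-c|\le0.07 .\]
Also $\partial M=1+O(\eps)$, and $\mu=\mu_0+O(\eps)$ by~\eqref{eq:gronwall}. For $A$ large enough, either $\nu=0$ or the angle between $\mu$ and $-\nu$ is below $60^\circ$. Since $2|\nu|\le|\mu|$, we obtain
\[(1+|\mu|^2)\,|\nu|^2+2\operatorname{Re}(\mu\bar\nu)\le2|\nu|^2-|\mu|\,|\nu|\le0 .\]
This is equivalent to $|\mu+\nu|\le|\mu|\,|1+\mu\bar\nu|$.
\end{proof}

\subsection{Composing the Moves}
\label{sec:compose}

A sequence of moves $M_1,\dots,M_m$ with sizes $\sigma_1,\dots,\sigma_m$ is \emph{nested} if $\sigma_j\le\sigma_i/2000$ whenever $i<j$ and the supports of $M_i$ and $M_j$ meet. For a nested sequence we put
\[\Phi_j:=M_1\circ\dots\circ M_j,\qquad F:=\Phi_m .\]
Later moves are applied first, and all poles and supports refer to the original points $p_v$. Let $F_{\ge\rho}$ and $F_{<\rho}$ be the compositions, in the same order, of the moves of size at least $\rho$ and of size less than $\rho$.

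When such a composition is applied to a point, we say that a move \emph{acts} if the current position of the point lies in its support. Two consecutive acting moves have intersecting supports. Hence the sizes of the acting moves grow by a factor of at least $2000$ each time.

\begin{lem}\label{lem:compose}
In a nested sequence, the parameter $c$ of every $M_j$ can be chosen by Lemma~\ref{lem:substitution} with $\Phi=\Phi_{j-1}$. With these choices, the following holds for every $\rho>0$.
\begin{enumerate}
\item $F=F_{\ge\rho}\circ F_{<\rho}$, and $F_{<\rho}$ displaces every point by $O(\eps\rho)$.
\item If $|z'-z|=O(\rho)$, then $DF_{\ge\rho}(z')=\partial F_{\ge\rho}(z)\cdot(I+O(\eps))$, where the first factor acts by complex multiplication.
\end{enumerate}
\end{lem}
\begin{proof}
We show by induction that $N_{\Phi_j}\le2C\eps/\sigma_j$ on the support of $M_j$. Near a point of this support, $\Phi_{j-1}$ is the identity or agrees with $\Phi_i$, where $M_i$ is the last earlier move whose support contains the point. Thus $N_{\Phi_{j-1}}\le C\eps/(1000\sigma_j)$ there, and Lemma~\ref{lem:substitution} applies. The chain rule gives $N_{\Phi_j}\le2N_{\Phi_{j-1}}\circ M_j+N_{M_j}$, which completes the induction.

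The support of $M_j$ misses the hole of every earlier move $M_i$. Indeed, if the two supports meet, then that of $M_j$ has diameter at most $\sigma_i/5$. It contains a vertex, and all vertices have distance more than $\sigma_i/4$ from the hole. By Lemma~\ref{lem:substitution} and induction, $|\mu_{\Phi_j}|\le A\eps$ outside the holes of $M_1,\dots,M_j$, and $|\mu_{\Phi_j}|\le2A\eps$ everywhere.

A move of size less than $\rho$ and a later move of size at least $\rho$ have disjoint supports, so they commute. This gives the factorization in part~1. The displacements of the acting moves are bounded by a geometric series.

Near any point, $F_{\ge\rho}$ is the identity or agrees with $\Phi_j$, where $M_j$ is the last move of size at least $\rho$ whose support contains the point. This holds because all moves that act after $M_j$ are larger. Hence $N_{F_{\ge\rho}}\le2C\eps/\rho$ and $|\mu_{F_{\ge\rho}}|\le2A\eps$ everywhere. Part~2 follows from~\eqref{eq:gronwall}.
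\end{proof}

Thus $F$ is close to a similarity at every place and scale, however many moves there are. The similarity itself may drift. We record its effect on lengths by
\[\phi(z,\rho):=\log\bigl(\rho\,|\partial F_{\ge\rho}(z)|\bigr).\]

\begin{lem}\label{lem:scale}
\begin{enumerate}
\item If $|z'-z|=O(\rho)$, then $\phi(z',\rho)=\phi(z,\rho)+O(1)$ and $|F(z')-F(z)|=O(2^{\phi(z,\rho)})$.
\item If $\rho'\le\rho$, then $-O(1)\le\phi(z,\rho)-\phi(z,\rho')\le2\log(\rho/\rho')+O(1)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part~1 is immediate from Lemma~\ref{lem:compose}. For $\rho/2\le\rho'\le\rho$ we have $F_{\ge\rho'}=F_{\ge\rho}\circ H$, where $H$ consists of moves with disjoint supports. So $|\partial F_{\ge\rho'}(z)|=(1+O(\eps))\,|\partial F_{\ge\rho}(z)|$. In particular, halving $\rho$ lowers $\phi$ by an amount between $0$ and $2$. Part~2 follows.
\end{proof}

\subsection{Placing the Vertices on Dyadic Grids}
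\label{sec:grid}

We treat the vertices one after the other. A vertex that is far from all earlier ones can make a large move, and can thus reach a coarse grid. The order matters.

\subsubsection*{Step 1: The order}

Given an order, call $w$ a \emph{record} for $u$ if $|p_w-p_u|<L_u$ and $p_w$ is strictly closer to $p_u$ than all vertices before $w$. The last record for $u$ is $u$ itself.

\begin{lem}\label{lem:records}
There is an order with non-increasing $L_u$ in which every vertex has $O(\Lambda)$ records. These records belong to at most $32$ classes.
\end{lem}
\begin{proof}
List the classes by non-increasing radius of their hubs. Let $w$ be a record for $u$. The disk of its hub has radius at least $L_u$. Since $r_w\le L_u$ by Lemma~\ref{lem:geometry}, this disk has distance at most $2L_u$ from $p_u$. So it contains a disk of radius $L_u$ that lies within distance $4L_u$ of $p_u$. No point lies in three disks $D_v$, so by comparing areas there are at most $32$ such hubs.

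Within a class of $m$ points we use backwards analysis~\cite{sei}. The bisectors of the points cut the plane into at most $m^4$ cells, and each cell ranks the points by distance. Fix a cell and order the points at random. The $j$-th point is closer than all earlier ones with probability $1/j$, and these events are independent. Their number $R$ satisfies $\mathbb E[2^R]=\prod_j(1+1/j)=m+1$. Hence some order has $2^R\le m^4(m+1)$ for all cells at once. As $p_u$ lies in the closure of a cell, the class contains $O(\Lambda)$ records for $u$.
\end{proof}

We fix this order and let $d_u$ be the minimum of $L_u$ and the distances from $p_u$ to all earlier vertices. Then $r_u\le d_u\le L_u$.

\subsubsection*{Step 2: The scale profiles}

We shall also adjust the distances from a vertex $w$ to the nearby members of its class, so that their logarithms have short descriptions. Let $X_w$ be the multiset of the integers
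\[\bigl\lceil\log(d_w/|p_v-p_w|)\bigr\rceil,\]
where $v\ne w$ runs through the members of the class of $w$ with $|p_v-p_w|<d_w$. It has at most $\Delta$ elements, and they lie in $[1,\Delta^2]$ by~\eqref{eq:range}. Put $\eta:=\eps/(100\Lambda)$, and let $P$ be the set of integer powers of $1+\eta$ in $[1/2,2\Delta^2]$. Then $|P|=O(\Lambda^3)$.

\begin{lem}\label{lem:profile}
There is a continuous piecewise linear function $\psi_w$ on $[0,\infty)$, with $\psi_w(0)=0$ and all slopes within $1\pm\eps/20$, that has the following property. If $x$ occurs $m\ge1$ times in $X_w$, then $\psi_w(x)$ is a signed sum of at most $1+\log(|X_w|/m)$ elements of $P$.
\end{lem}
\begin{proof}
Build a weight-balanced search tree as in~\cite{meh}: take a median of $X_w$ as the root, and recurse on the smaller and on the larger values. If the root has depth $1$, then a value of multiplicity $m$ has depth at most $1+\log(|X_w|/m)\le1+\Lambda$.

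Start with $\psi_w(x)=x$ and the single breakpoint $0$. Insert the values as new breakpoints, parents before children. When $x$ is inserted, a nearest old breakpoint $x^*$ is $0$ or an ancestor of $x$. Change $\psi_w(x)$ by rounding $|\psi_w(x)-\psi_w(x^*)|$ up to a power of $1+\eta$. Keep the values at the old breakpoints and the slope of the unbounded piece, and interpolate linearly.

Since $x^*$ is nearest, the slopes next to $x$ change by a factor within $1\pm\eta$. Each slope is changed at most $1+\Lambda$ times, so it stays within $1\pm\eps/20$. Hence the rounded differences lie in $P$, and $\psi_w(x)$ has one more summand than $\psi_w(x^*)$.
\end{proof}

\subsubsection*{Step 3: The moves}

For every vertex $u$ in turn we append moves $M_{u,1},M_{u,2},\dots$ to our sequence. The pole of $M_{u,i}$ is given by Lemma~\ref{lem:empty} with $\rho=2^{-20i}d_u$. We stop after the first $i\ge1$ with $2^{-20i}d_u\le r_u$.

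A move of $u$ of size $\sigma$ has its support within distance $201\sigma$ of $p_u$. So the support contains no earlier vertex. The sequence is nested. For two moves of the same vertex this is clear. Suppose the support meets that of a move of size $\sigma'$ of a later vertex $u'$. Then
\[2^{20}\sigma'\le d_{u'}\le|p_u-p_{u'}|\le201(\sigma+\sigma'),\]
and hence $\sigma'\le\sigma/2000$.

The parameters $c$ are chosen as in Lemma~\ref{lem:compose}. It remains to choose $s$ and $t$.

The first move places the vertex, and has $t=0$. Let $\sigma$ be its size and let $\Phi$ be the composition of all earlier moves. As $s$ varies, $M_{u,1}(p_u)$ covers the disk of radius $\eps\sigma$ around $p_u$. On this disk $D\Phi=\partial\Phi(p_u)(I+O(\eps))$, by the proof of Lemma~\ref{lem:compose}. So its image under $\Phi$ contains a disk of radius $2^{k_u}$, where
\[k_u:=\bigl\lfloor\log\bigl(\eps\sigma\,|\partial\Phi(p_u)|/2\bigr)\bigr\rfloor .\]
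We choose $s$ such that $\Phi(M_{u,1}(p_u))\in2^{k_u}\Z^2$.

The other moves realize the profile. For $i\ge2$ we put $s=0$ and define $t$ by
\begin{equation}\label{eq:t}
\log(1+\eps t)=20-\psi_u(20i)+\psi_u(20i-20).
\end{equation}
The right side lies in $[-\eps,\eps]$, so $|t|\le1$. This completes the definition of $F$ and of the points $q_u=F(p_u)$.

\begin{lem}\label{lem:placed}
For every vertex $u$ we have $q_u\in2^{k_u}\Z^2$, with $k_u\ge\phi(p_u,d_u)-O(\log\Lambda)$. For $r_u\le\delta\le d_u$ we have
\[\phi(p_u,d_u)-\phi(p_u,\delta)=\psi_u\bigl(\log(d_u/\delta)\bigr)+O(1).\]
\end{lem}
\begin{proof}
The moves of later vertices are the identity near $p_u$, and the moves $M_{u,i}$ with $i\ge2$ fix $p_u$. Hence $q_u=\Phi(M_{u,1}(p_u))$. Let $\sigma_i$ be the size of $M_{u,i}$. Near $p_u$ we have $F_{\ge\sigma_i}=\Phi\circ M_{u,1}\circ\dots\circ M_{u,i}$. For $i=1$ this gives $k_u=\phi(p_u,\sigma_1)+\log\eps+O(1)$. In general, \eqref{eq:jet} and~\eqref{eq:t} give
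\[\phi(p_u,\sigma_1)-\phi(p_u,\sigma_i)=\psi_u(20i)+O(1).\]
Now $d_u$ is within a constant factor of $\sigma_1$, and $\delta$ is within a constant factor of some $\sigma_i$. Both claims follow from Lemma~\ref{lem:scale}.
\end{proof}

\begin{lem}\label{lem:planar}
The points $q_u$ define a straight-line embedding of $G$ without crossings.
\end{lem}
\begin{proof}
Consider a face, possibly the outer one, with longest side $\ell$, and put $\rho=\ell/1000$. We show that passing from $p$ to $q$ rotates its three sides by a common angle, up to errors $O(\eps\Lambda)$. By Lemma~\ref{lem:compose}, the factor $F_{\ge\rho}$ contributes a common angle and errors $O(\eps)$. The factor $F_{<\rho}$ is a composition of maps $H_w$, one for every vertex $w$, where $H_w$ consists of the moves of $w$ of size less than $\rho$.

\emph{Each $H_w$ changes the direction from any point to any other point by $O(\eps)$.}
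Let $\sigma_k$ and $t_k$ be the size and the parameter $t$ of $M_{w,k}$. Apply $H_w$ to a point $z$, and let $M_{w,i}$ be the first move that acts. The moves with index at least $2$ fix $p_w$ and are $2$-Lipschitz. Hence $M_{w,k}$, for $k\le i$, is applied at distance $O(2^{i-k}\sigma_i)$ from $p_w$. Its derivative there is $(1+\eps t_k)(I+O(1000^{k-i}\eps))$. Multiplying, we see that $DH_w(z)$ is a positive multiple of $I+O(\eps)$. Integration along a segment proves the claim.

\emph{Only $O(\Lambda)$ of the maps $H_w$ act on a corner $u$ of the face.}
Suppose that a move of $w$ of size $\sigma<\rho$ acts on it. The moves that acted before have displaced $p_u$ by less than $\sigma$. Since $\ell\le2L_u$, we get
\[|p_u-p_w|\le202\sigma<\min(d_w/2,\,L_u).\]
All vertices before $w$ have distance at least $d_w$ from $p_w$, so $w$ is a record for $u$. Now use Lemma~\ref{lem:records}.

For small $\eps_0$ the total error of each side is below $10^\circ$. The largest angle of the triangle was between $60^\circ$ and $155^\circ$, so the triangle keeps its orientation. The piecewise affine map given by $p_u\mapsto q_u$ thus preserves the orientation of every interior face, and it maps the boundary homeomorphically onto the boundary of a triangle. By counting preimages with the winding number, it is a homeomorphism onto this triangle.
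\end{proof}

\subsection{Analysis of the Number of Slopes}
\label{sec:analysis}

Let $K_u:=\lfloor\phi(p_u,L_u)\rfloor$. The edges at $u$ now have length $O(2^{K_u})$, and we must count the possible positions of $q_u$ relative to the grid of mesh $2^{K_u}$.

\begin{lem}\label{lem:code}
There is a set $U\subset\C$ of size $2^{O(\Lambda\log\Lambda)}$, depending only on $\Delta$, such that $q_u\in2^{K_u}(\Z^2+U)$ for every vertex $u$.
\end{lem}
\begin{proof}
Let $w_1,\dots,w_m=u$ be the records for $u$. Put $\delta_0=L_u$ and $\delta_i=|p_{w_i}-p_u|$, so that
\[\delta_0>\delta_1>\dots>\delta_m=0,\qquad\delta_{m-1}\ge r_u .\]
For $0\le i<m$ let $y_i:=\min_{j\le i}\lfloor\phi(p_u,\delta_j)\rfloor$. Then $y_0=K_u$, and $y_i=\phi(p_u,\delta_i)+O(1)$ by Lemma~\ref{lem:scale}. Choose $z_i\in2^{y_i}\Z^2$ with $|z_i-q_u|\le2^{y_i}$.

We describe $2^{-K_u}(q_u-z_0)$ by a bit string that can be decoded with knowledge of $\Delta$ alone. The decoder measures all points from $z_0$ in units of $2^{K_u}$. In round $i<m$ it learns $y_{i-1}-y_i$ and $z_i$, and in round $m$ it learns $q_u$. Markers for the cases below cost $O(1)$ bits per round.

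Call round $i$ \emph{long} if $\delta_i\le\delta_{i-1}/4$. If it is not long, then $y_{i-1}-y_i=O(1)$ and $|z_i-z_{i-1}|=O(2^{y_i})$, so $O(1)$ bits suffice.

Let round $i$ be long and write $w=w_i$. All vertices before $w$ have distance at least $\delta_{i-1}$ from $p_u$, and $L_w\ge L_u$. Therefore $d_w\ge\frac34\delta_{i-1}$. By Lemmas~\ref{lem:scale} and~\ref{lem:placed}, $q_w$ lies on the grid of mesh $2^{y_{i-1}-b}$, for a fixed positive integer $b=O(\log\Lambda)$. Its distance from $z_{i-1}$ is $O(2^{y_{i-1}})$. Hence $O(\log\Lambda)$ bits specify $q_w$ exactly. If $i=m$, we are done. Otherwise $|z_i-q_w|=O(2^{y_i})$, so $z_i$ costs $O(1)$ bits once $y_{i-1}-y_i$ is known.

As $m=O(\Lambda)$, we have spent $O(\Lambda\log\Lambda)$ bits so far. It remains to describe $y_{i-1}-y_i$ in the long rounds with $i<m$. Let $Y$ be the class of $w$, and let $n_Y(\delta)$ be the number of its members at distance at most $\delta$ from $p_u$.

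\medskip\noindent
\textbf{Case 1:} $i=1$ or $n_Y(\delta_i/4)=0$.\\
We write the difference in binary. It is $O(\Delta^2)$ by~\eqref{eq:range} and Lemma~\ref{lem:scale}, so this takes $O(\Lambda)$ bits. If $n_Y(\delta_i/4)=0$, then no later long round has its record in $Y$. So this case occurs at most $33$ times.

\medskip\noindent
\textbf{Case 2:} $i>1$ and $n_Y(\delta_i/4)>0$.\\
Here $d_w\le|p_w-p_{w_{i-1}}|\le\frac54\delta_{i-1}$ and $r_w\le\delta_i\le d_w/3$. Lemmas~\ref{lem:scale} and~\ref{lem:placed} give
\[y_{i-1}-y_i=\psi_w\bigl(\log(d_w/\delta_i)\bigr)+O(1).\]
The vertices counted by $n_Y(\delta_i/4)$ have distance between $\frac34\delta_i$ and $\frac54\delta_i$ from $p_w$. They all contribute to $X_w$, with at most two different values. So some value $x=\log(d_w/\delta_i)+O(1)$ has multiplicity at least $n_Y(\delta_i/4)/2$. On the other hand, $|X_w|\le n_Y(2\delta_{i-1})$. By Lemma~\ref{lem:profile}, $y_{i-1}-y_i$ differs by $O(1)$ from a signed sum of at most
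\begin{equation}\label{eq:summands}
2+\log n_Y(2\delta_{i-1})-\log n_Y(\delta_i/4)
\end{equation}
elements of $P$. Each summand costs $O(\log\Lambda)$ bits, and the error costs $O(1)$ bits.

\medskip
Finally we add up~\eqref{eq:summands}. Fix $Y$, and split its rounds of Case~2 into three subsequences by taking every third round. If $i<j$ are consecutive in a subsequence, then two long rounds lie between them, so $2\delta_{j-1}\le\delta_i/4$. The logarithms in each subsequence therefore telescope to at most $\log|Y|$. There are at most $32$ classes, so the total number of summands is $O(\Lambda)$.

The whole string has $O(\Lambda\log\Lambda)$ bits. Let $U$ be the set of outputs of the decoder on strings of at most this length.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm:main}
For every $\Delta\ge3$ there is a set of $\Delta^{O(\log\log\Delta)}$ slopes, such that every planar graph of maximum degree at most $\Delta$ has a crossing-free straight-line embedding that uses only these slopes. If the graph has $n$ vertices, the coordinates can be chosen as integers with $O(n\log\Delta)$ bits.
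\end{thm}
\begin{proof}
We triangulate as in Section~\ref{sec:disks} and take the embedding of Lemma~\ref{lem:planar}. Let $uv$ be an edge with $K_u\le K_v$, and let $\ell=|p_u-p_v|$. We have $r_u\le\ell\le2L_u$ and $r_v\le\ell\le2L_v$. By~\eqref{eq:range} and Lemma~\ref{lem:scale}, both $K_u$ and $K_v$ equal $\phi(p_u,\ell)+O(\Delta^2)$. So $j:=K_v-K_u=O(\Delta^2)$.

The vector $2^{-K_u}(q_u-q_v)$ has length $O(1)$, and it lies in $\Z^2+U-2^jU$ by Lemma~\ref{lem:code}. The set of all such vectors depends only on $\Delta$. Its size is
\[O(\Delta^2\,|U|^2)=2^{O(\Lambda\log\Lambda)}=\Delta^{O(\log\log\Delta)} .\]

For the coordinates, apply Lemma~\ref{lem:ring} along a path from an outer vertex. The degrees sum to less than $6n$, so $d_u\ge r_u\ge(20\Delta)^{-6n}$. The outer triangle has sides shorter than $2$, so all moves have size less than $2$. Hence $\phi(p_u,2)=1$, and the embedding has diameter $O(1)$. Lemmas~\ref{lem:scale} and~\ref{lem:placed} give $k_u\ge-O(n\log\Delta)$. We translate one vertex to the origin and scale by $2^{-\min_uk_u}$.
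\end{proof}

\section{An Example: a Stacked Strip}

The following example illustrates the construction and is not used in the proofs. Start with a triangle $vu_0u_1$. For $j=2,\dots,m$ insert $u_j$ into the face $vu_{j-2}u_{j-1}$. The vertex $v$ has degree $m+1$, and the disks of the $u_j$ shrink towards a point on the boundary of $D_v$.

To see the picture near this point, replace $D_v$ by the lower half-plane. The radii $\vartheta^j$ and the centers
\[\bigl(\xi+(-\vartheta)^jx_0,\ 0.9\,\vartheta^j\bigr)\]
satisfy~\eqref{eq:pattern} on the edges $u_ju_{j+1}$ and $u_ju_{j+2}$, for a suitable $x_0$, if $4\vartheta^2-13\vartheta+4=0$. This gives $\vartheta=(13-\sqrt{105})/8\approx0.344$. If $u_j$ is rounded within its own disk, it keeps about $1.54\,j$ binary digits of $\xi$. We have no control over these digits, so such a rounding must provide exponentially many slopes for the edge $vu_m$.

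Suppose instead that $u_m$ is treated before the other $u_j$. Its first move carries the whole tail of the strip along and puts $u_m$ on a coarse grid. Every other $u_j$ then ends up at $q_{u_m}$ plus a short integer vector times a power of two. Only polynomially many positions are possible relative to the coarse grid.

In general such strips branch, and a vertex can lie behind $\Theta(\log\Delta)$ branchings. We spend $O(\log\log\Delta)$ bits on each of them, in part to give the order of magnitude of the number of scales up to the next one. Our moves change this number only by a factor close to $1$. A polynomial bound along these lines would need stronger moves that still preserve the orientation of all faces.

\end{document}
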